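\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,stmaryrd}
\usepackage{hyperref}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\M{\mathbf{M}}
\def\N{\mathbf{N}}
\def\F{\mathbf{F}}
\def\E{\mathbb{E}}
\def\d{\mathrm{d}_c}
\def\n{\mathsf{n}}
\def\e{\varepsilon}
\def\res{\mathbin{\llcorner}}
\def\spt{\operatorname{spt}}
\def\vol{\mathrm{vol}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{dfi}[pro]{Definition}
\newenvironment{pf}{\begin{trivlist}\item[]{\bf Proof\ }}
{\mbox{}\hfill\rule{.08in}{.08in}\end{trivlist}}

\title[Integral currents on Heisenberg groups]{Flat compactness of integral currents on Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Federer--Fleming compactness theorem for integral Rumin currents on Heisenberg groups, in every dimension, for the flat distance defined with integral fillings. The main step is a rectifiability criterion by horizontal slices, which rests on a Liouville theorem for cycles of constant direction. We also obtain deformation and boundary rectifiability theorems. An example in $\HH^1\times\R$ shows that the result does not extend to all Carnot groups.
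\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A.~Julia and P.~Pansu \cite{JP} showed that, on a Carnot group, Rumin currents with bounded normal mass and support in a given compact set form a compact set for the flat topology. Their motivation was a theory of integral currents, for which one must also know that rectifiability and integer multiplicities survive in the limit. On the Heisenberg group $\HH^n$, this is known in dimensions $m\le n$, where integral Rumin currents are horizontal Federer--Fleming currents, see \cite{FP} and \cite[Appendix A]{Orriols}. For cycles of codimension one, it follows from the structure of sets of finite perimeter \cite{FSSC01}. The general case $m>n$ was left open. A slicing approach is developed in \cite{Can,AC}, and B.~Franchi and P.~Pansu ask whether flat limits of submanifolds with bounded normal mass are currents of integration \cite[Question 4 after Theorem 1.1]{FP}. We show that they are, and we prove the compactness theorem for integral currents in all dimensions.

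In Euclidean space, closure can be derived from $0$-dimensional slices \cite{White99,AK} or by blow-up \cite{White89}. We combine these two ideas, slicing only by cosets of horizontal subgroups. A local form of the Julia--Pansu theorem makes the slices converge. Blow-ups are cycles of constant direction, and the difficulty lies in dimension $n+1$, where being such a cycle is a second order system. We prove that its nonnegative solutions are invariant under the center. This leads to a cone condition, and D.~Vittone's theorems on intrinsic Lipschitz graphs \cite{Vittone} give rectifiability.

To obtain integral fillings, we prove a deformation theorem. It adapts R.~Young's approximation of Lipschitz chains at dyadic scales \cite{Young13,Young16}, and it uses intersection numbers with randomly translated cells, as in \cite{White99b}. Related arguments appear in \cite{FP} for $m\le n$.

\subsection{Rumin forms}

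We write $\HH=\HH^n=H\times\R$, where $H=\R^{2n}$ carries its standard scalar product and symplectic form $\Omega$, and
$$(z,t)(z',t')=(z+z',t+t'+\tfrac12\Omega(z,z')).$$
The dilations are $\delta_r(z,t)=(rz,r^2t)$, and $Q=2n+2$. The left-invariant fields $X_h=\partial_h+\frac12\Omega(z,h)\partial_t$, $h\in H$, and $Z=\partial_t$ satisfy $[X_h,X_{h'}]=\Omega(h,h')Z$. The contact form $\theta=dt-\frac12\Omega(z,dz)$ satisfies $d\theta=-\Omega$. We fix a left-invariant homogeneous distance $d$ with the Besicovitch covering property \cite{LR}, so that the differentiation theorems hold for all Radon measures. Balls $B(p,r)$ are closed, $B(r)=B(0,r)$ and $\|x\|=d(0,x)$.

A \emph{Rumin form} of degree $k$ is a function on $\HH$ with values in
$$E_0^k=\begin{cases}\Lambda^kH^*/(\Omega\wedge\Lambda^{k-2}H^*)&\text{if }k\le n,\\ \{\theta\wedge\beta\,;\,\beta\in\Lambda^{k-1}H^*,\ \Omega\wedge\beta=0\}&\text{if }k>n.\end{cases}$$
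For $k\le n$, it is a differential form taken modulo $\theta$ and $\Omega$. Rumin's differential $\d$ is induced by the exterior differential, except in degree $n$. There, $\d\alpha=d\tilde\alpha$, where $\tilde\alpha$ is any representative of $\alpha$ such that $\theta\wedge d\tilde\alpha=0$. The operator $\d$ is homogeneous in the fields $X_h$, of order $2$ in degree $n$ and of order $1$ otherwise. There is a chain map $\Pi$ from de Rham's complex to Rumin's complex, given by differential operators, which fixes Rumin forms of degree $>n$. See \cite{Rumin94,Rumin05} for these facts.

Under dilations, constant Rumin $k$-forms have weight
$$w(k)=k\quad\text{if }k\le n,\qquad w(k)=k+1\quad\text{if }k>n.$$
Note that $w(k)+w(2n+1-k)=Q$.

\subsection{Rumin currents}

An $m$-dimensional \emph{Rumin current} is a continuous functional on compactly supported smooth Rumin $m$-forms. Its boundary is $\partial_cT(\omega)=T(\d\omega)$. Throughout, $q=2n+1-m$ denotes the codimension. We identify $T$ with the distributional Rumin $q$-form such that $T(\omega)=\int T\wedge\omega$. Then $\partial_c=\pm\d$.

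The mass $\M$ is dual to the uniform norm. As in \cite{JP},
$$\N(T)=\M(T)+\M(\partial_cT),\qquad \F(T)=\inf\{\M(S)+\M(R)\,;\,T=S+\partial_cR\},$$
and $T$ is \emph{normal} if $\N(T)<\infty$. A current of locally finite mass can be written $T=\vec T\,\|T\|$, where $\|T\|$ is a Radon measure and $\vec T$ takes its values in the unit sphere of $E_0^q$.

\subsection{Integral currents}

The building blocks are the currents of integration introduced in \cite{FSSC07}.

\medskip
\textbf{Low dimensions.} For $m\le n$, an \emph{elementary current} is a current $\phi_\#\cur{A}$, where $A\subset\R^m$ is compact and $\phi:A\to(\HH,d)$ is Lipschitz. Its tangent planes are horizontal and isotropic almost everywhere.

\medskip
\textbf{High dimensions.} Let $m>n$. Let $U\subset\HH$ be open and let $f:U\to\R^q$ be continuous, with a continuous and surjective horizontal differential $d_Hf$. Then $\Sigma=\{f=0\}$ is called a \emph{regular submanifold}. It carries the current
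$$\cur{\Sigma}=\n_f\,\mu_f,\qquad \n_f=[d_Hf_1\wedge\dots\wedge d_Hf_q]\in E_0^q,$$
where $\mu_f=\delta_0\circ f$ is the measure described in Section \ref{sec:sub}. If $f$ is of class $C^1$, this is ordinary integration on $\Sigma$. An \emph{elementary current} is a restriction $\cur{\Sigma}\res A$ to a compact set $A\subset\Sigma$. For $q=0$, it is the characteristic function of a compact set.

\begin{dfi}
A Rumin current is \emph{integer rectifiable} if it has compact support and is a limit in mass of finite integer combinations of elementary currents. It is \emph{integral} if its boundary is integer rectifiable too. For a compact set $K'$, the \emph{integral flat norm} $\mathcal F_{K'}(T)$ is the infimum of $\M(S)+\M(R)$ over all decompositions $T=S+\partial_cR$ where $S$ and $R$ are integer rectifiable and supported in $K'$.
\end{dfi}

For $m>n$, every Euclidean integer rectifiable current restricts to an integer rectifiable Rumin current. Indeed, a $C^1$ submanifold is regular at the points where its tangent space is not horizontal, and Rumin $m$-forms vanish on it at the other points.

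\medskip
\textbf{Admissible chains.} A singular simplex in $\HH$ is \emph{admissible} if it is Lipschitz for the Euclidean distance, and its restriction to each face of dimension $\le n$ (possibly the whole simplex) is Lipschitz for $d$. By Stokes' formula, it defines an integral Rumin current, on which $\partial_c=\partial$. We write $|P|$ for the sum of the absolute values of the coefficients of a chain $P$.

\subsection{Results}

All statements hold for $n\ge1$ and $0\le m\le 2n+1$.

\begin{thm}[Compactness]\label{thm:compact}
Let $K\subset\HH^n$ be compact and let $K'$ be a compact neighborhood of $K$. For every $\Lambda>0$, the set of $m$-dimensional integral Rumin currents $T$ with $\spt T\subset K$ and $\N(T)\le\Lambda$ is compact for $\mathcal F_{K'}$.
\end{thm}

Compared with \cite[Theorem 1]{JP}, the limits are integral, and so are the fillings which witness the convergence. Theorem \ref{thm:compact} follows from the next two results.

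\begin{thm}[Closure and boundary rectifiability]\label{thm:closure}\
\begin{enumerate}
\item A weak limit of integer rectifiable Rumin currents with bounded normal masses and supports in a fixed compact set is integer rectifiable.
\item An integer rectifiable Rumin current whose boundary has finite mass is integral.
\end{enumerate}
\end{thm}

\begin{thm}[Deformation]\label{thm:def}
There are a constant $C$ and a finite list of admissible simplices with the following property. Let $T$ be a normal $m$-current with compact support and let $\e>0$. Then $T=P+\partial_cR+S$, where $P$ is a finite real combination of left translates of simplices of the list dilated by $\delta_\e$, and
\begin{gather*}
|P|\le C\e^{-w(m)}\M(T),\qquad \M(P)\le C\M(T),\qquad \M(\partial_cP)\le C\M(\partial_cT),\\
\M(R)\le C\e^{w(m+1)-w(m)}\M(T),\qquad \M(S)\le C\e^{w(m)-w(m-1)}\M(\partial_cT).
\end{gather*}
(Here $R=0$ if $m=2n+1$, and $S=0$ if $m=0$.) If $\e\le1$, then also $|P|\le C\e^{-Q}\F(T)$. The supports of $P,R,S$ lie within distance $C\e$ of $\spt T$. If $T$ is integer rectifiable, then $P$ has integer coefficients and $R,S$ are integer rectifiable.
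\end{thm}

Thus integral currents are exactly the flat limits of integer admissible chains with bounded normal masses and supports. An isoperimetric inequality and a solution of Plateau's problem follow, see Corollary \ref{cor:iso}.

Since the theorem of \cite{JP} holds on every Carnot group, one may hope that the closure theorem does too. This is false.

\begin{thm}[Failure of closure]\label{thm:example}
Let $2<\alpha<3$. On $\HH^1\times\R$, there are polyhedral $2$-dimensional Rumin cycles with integer coefficients, bounded masses and bounded supports, whose faces lie in left cosets of homogeneous subgroups, and which converge in the flat topology to a cycle $T$ with the following property. The restriction of $\|T\|$ to some compact set is nonzero and Ahlfors regular of dimension $\alpha$.
\end{thm}

Hence $\|T\|$ is not a sum of measures $\vartheta_j\mathcal H^j\res E_j$ with $j$ an integer and $E_j$ of $\sigma$-finite $\mathcal H^j$ measure. So $T$ is not rectifiable in any sense modelled on homogeneous subgroups. We do not determine the class of Carnot groups on which closure holds.

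\section{Preliminaries}

\subsection{Isotropic planes}\label{sec:iso}

Let $1\le q\le n$. An isotropic $q$-plane $V\subset H$ is a subgroup of $\HH$. We always orient it and denote by $v$ its unit $q$-vector. Elements of $E_0^q$ can be evaluated on $v$. We use two standard facts.
\begin{itemize}
\item[(L1)] Oriented isotropic $q$-planes form a connected analytic manifold, and their $q$-vectors span the dual of $E_0^q$. So do the $q$-vectors of any nonempty open subset, by analyticity.
\item[(L2)] A subspace of $H$ of codimension $q$ has an isotropic complement \cite{FSSC07}. Equivalently, a nonzero simple $q$-covector is nonzero on some $v$.
\end{itemize}

Let $W=V^\perp\times\R$, so that $\HH=W\cdot V$. The projection $\pi:\HH\to W\simeq\HH/V$ is
\begin{equation}\label{eq:pi}
\pi(z'+z'',t)=(z',t-\tfrac12\Omega(z',z'')),\qquad z'\in V^\perp,\ z''\in V.
\end{equation}
Lebesgue measure $dy$ on $W$ is invariant under the left action of $\HH$ and homogeneous of degree $m+1$. In particular, $\pi(B(p,r))$ has measure $cr^{m+1}$, with $c$ independent of $p$ and $r$. The form $\pi^*dy=\pm\iota_v\vol$ is a closed Rumin $m$-form, since $V$ is horizontal and isotropic.

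For a current $T$ of locally finite mass, let $T[v]$ be the signed measure $\vec T(v)\|T\|$. Then $T(\chi\,\pi^*dy)=\pm T[v](\chi)$.

\subsection{Regular submanifolds}\label{sec:sub}

Let $\Sigma=\{f=0\}$ be regular, of codimension $1\le q\le n$. The measure $\mu_f$ is the weak limit of the functions $\rho_\e\circ f$, where $\rho_\e$ is an approximate identity on $\R^q$. By (L2), every point of $\Sigma$ has $\n_f(v)\ne0$ for some $v$. Near such a point, $\Sigma$ is the image of a continuous section $\Phi$ of $\pi$, by the implicit function theorem of \cite{FSSC07}. A change of variables on each coset of $V$ gives, near this point,
\begin{equation}\label{eq:muf}
\mu_f=|\n_f(v)|^{-1}\,\Phi_\#dy.
\end{equation}
By the area formula of \cite{FSSC07}, $\mu_f$ and $\mathcal H^{m+1}\res\Sigma$ have the same null sets.

Left convolution produces smooth maps $f_j$ such that $f_j\to f$ and $d_Hf_j\to d_Hf$ locally uniformly. The sections $\Phi_j$ converge locally uniformly, so \eqref{eq:muf} shows that $\mu_{f_j}\to\mu_f$. Therefore, on relatively compact open subsets of $U$, the current $\cur\Sigma$ is the weak limit of the smooth cycles $\cur{\Sigma_j}=\cur{\{f_j=0\}}$, and the mass measures converge weakly as well.

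We shall recognize regular submanifolds by a cone condition. Let
$$\mathcal C_\eta=\{yh\,;\,y\in W,\ h\in V,\ \|y\|\le\eta\|h\|\}.$$

\begin{pro}[{\cite[Theorems 1.2 and 1.5]{Vittone}}]\label{pro:vittone}
Let $\eta>0$ and let $E\subset\HH$ satisfy $E\cap p\,\mathcal C_\eta=\{p\}$ for all $p\in E$. Then $E$ is covered, up to an $\mathcal H^{m+1}$-null set, by countably many regular submanifolds of codimension $q$.
\end{pro}

\subsection{Local flat convergence}

We recall the homotopy formula of \cite{BFP} and \cite[Section 3.2]{JP}. For every $r>0$,
\begin{equation}\label{eq:homotopy}
1=\d\mathsf K+\mathsf K\d+\mathsf S,
\end{equation}
where $\mathsf K$ and $\mathsf S$ are left-invariant convolution operators with kernels supported in $B(r)$. The kernel of $\mathsf K$ is integrable and that of $\mathsf S$ is smooth.

We say that currents $T_j$ \emph{converge boundedly} to $T$ on an open set $U$ if they converge weakly there, and $\|T_j\|$ and $\|\partial_cT_j\|$ are uniformly bounded on each compact subset of $U$.

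\begin{lem}\label{lem:flat}
Let $T_j$ converge boundedly to $T$ on $U$.
\begin{enumerate}
\item If $U=\HH$ and the supports lie in a fixed compact set, then $\F(T_j-T)\to0$.
\item If $m>n$ and $\chi\in C_c^\infty(U)$, then $\chi(T_j-T)=\alpha_j+\d\beta_j$, where $\alpha_j$ and $\beta_j$ are supported in $\spt\chi$ and tend to $0$ in $L^1$.
\end{enumerate}
\end{lem}

\begin{pf}
Assertion (1) is \cite[Theorem 1]{JP}. For (2), take $r$ small. If locally bounded measures tend weakly to $0$, their convolutions with a compactly supported integrable kernel tend to $0$ in $L^1_{\rm loc}$: this is clear for smooth kernels, and follows in general from Young's inequality. So \eqref{eq:homotopy} gives $T_j-T=\alpha'_j+\d\beta'_j$ near $\spt\chi$, with $\alpha'_j,\beta'_j\to0$ in $L^1$. The degree of $\beta'_j$ is $q-1<n$, hence $\chi\,\d\beta'_j=\d(\chi\beta'_j)-[d_H\chi\wedge\beta'_j]$.
\end{pf}

\section{Slices}

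In this section and the next two, $1\le q\le n$ unless otherwise stated.

Let $T$ have locally finite mass. We say that $T$ has \emph{slices} $\lambda_y$ along $V$ if
$$T[v]=\int_W\lambda_y\,dy,$$
where $\lambda_y$ is a measurable family of signed Radon measures carried by the cosets $yV$, and $\int|\lambda_y|\,dy$ is locally finite. Slices exist if and only if $|T[v]|$ vanishes on $\pi^{-1}(Y)$ for every null set $Y$. They are then unique for almost every $y$, and $|T[v]|=\int|\lambda_y|\,dy$.

\begin{dfi}
$T$ has \emph{integer slices} if it has slices along every isotropic $q$-plane, and almost all of them are locally finite integer combinations of Dirac masses.
\end{dfi}

\begin{lem}\label{lem:rectslices}
Integer rectifiable currents have integer slices.
\end{lem}

\begin{pf}
Let $T=\cur\Sigma\res A$. Then $T[v]$ vanishes where $\n_f(v)=0$. By \eqref{eq:muf}, the rest of $T[v]$ is a countable sum of mutually singular measures $\pm\Phi_\#(dy\res Y)$. As the total mass is finite, almost every slice is a finite integer combination of Dirac masses. Next, if $T_j\to T$ in mass, a subsequence of the slices converges in total variation for almost every $y$, so the property passes to the limit.
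\end{pf}

\begin{lem}\label{lem:slices}
Let $T_j$ converge boundedly to $T$ on $U$, and let $T_j$ have slices $\lambda_{j,y}$ along $V$. Then $T$ has slices $\lambda_y$ along $V$. For almost every $y$, a subsequence of $(\lambda_{j,y})$, depending on $y$, has locally bounded mass and converges weakly to $\lambda_y$. In particular, if all $T_j$ have integer slices, so does $T$.
\end{lem}

\begin{pf}
Let $\chi\in C_c^\infty(U)$ and write $\chi(T_j-T)=\alpha_j+\d\beta_j$ as in Lemma \ref{lem:flat}. For smooth $\psi$ on $W$, the Rumin form $\pi^*(\psi\,dy)$ is closed, so $\d\beta_j$ vanishes on it. Hence
$$\pi_\#(\chi T_j[v])-\pi_\#(\chi T[v])=\pi_\#(\alpha_j[v])\longrightarrow0$$
in total variation. Thus $\pi_\#(\chi T[v])$ is absolutely continuous for every $\chi$, and $T$ has slices. Moreover, $\lambda_{j,y}(\chi)\to\lambda_y(\chi)$ in $L^1(dy)$. After extraction, this holds for almost every $y$ and all $\chi$ in a countable dense family.

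Exhaust $U$ by compact sets $K_i$, and choose $c_i>0$ so that $\sum_ic_i\|T_j\|(K_i)$ is bounded. By Fatou's lemma, $\liminf_j\sum_ic_i|\lambda_{j,y}|(K_i)<\infty$ for almost every $y$. This provides the subsequence. Finally, a weak limit of integer combinations of Dirac masses with locally bounded mass is again such a combination.
\end{pf}

\section{Cycles of constant direction}

This section is devoted to the following Liouville theorem. For $q=1$, it corresponds to the study of sets with constant normal in \cite{FSSC01}. The covector $\xi$ is not assumed to be simple.

\begin{thm}\label{thm:liouville}
Let $\xi\in E_0^q\setminus\{0\}$. Let $\nu$ be a nonnegative Radon measure on $\HH$ such that $\nu(B(r))$ grows at most polynomially. If $\d(\nu\xi)=0$, then $Z\nu=0$.
\end{thm}

\subsection{The first order case}

Assume $q<n$. The equation says that $d_H\nu$ takes its values in
$$\mathcal N=\{\alpha\in H^*\,;\,\alpha\wedge\xi=0\text{ in }E_0^{q+1}\}.$$
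Suppose that $\dim\mathcal N>q$. By (L1) and (L2), there is an isotropic $(q+1)$-plane $V'$ such that $\xi|_{V'}\ne0$ and the restriction map $\mathcal N\to V'^*$ is onto. Indeed, each condition holds outside a proper analytic subset. Then $\alpha\wedge\xi|_{V'}=0$ for all $\alpha\in V'^*$, which is absurd.

So $\dim\mathcal N<n$, and $X_h\nu=0$ for all $h$ in a subspace of dimension $>n$. This subspace is not isotropic, hence $Z\nu=0$.

\subsection{A scalar Liouville theorem}

The second order case will be reduced to the following classical fact.

\begin{lem}\label{lem:scalar}
Let $L=\sum_{i=1}^rX_{a_i}^2+cZ$, with $a_i\in H$ and $c\in\R$. If $\nu\ge0$ has polynomial growth and $L\nu=0$, then $X_{a_i}\nu=0$ for all $i$.
\end{lem}

\begin{pf}
Left convolution with nonnegative test functions reduces the claim to smooth solutions $u\ge0$ of polynomial growth. Restrict $u$ to a left coset of the homogeneous subgroup $G$ whose Lie algebra is generated by the $X_{a_i}$ and $cZ$. On $G$, the operator $L$ is homogeneous and satisfies H\"ormander's condition. For a homogeneous left-invariant operator $D$ of degree $k$ on $G$, hypoellipticity and scaling give
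$$|Du(x)|\le C_Dr^{-k}\sup\nolimits_{B(x,r)\cap G}|u|.$$
Letting $r\to\infty$, we see that $Du=0$ for large $k$, so $u$ is a polynomial on $G$ (compare \cite{Geller}).

Its top homogeneous part $u_0$ is nonnegative and satisfies $Lu_0=0$. If its degree were positive, $u_0$ would vanish at the origin. By Bony's maximum principle \cite{Bony}, it would then vanish at every point reached from the origin along the fields $\pm X_{a_i}$ and $cZ$. These points form a set with nonempty interior in $G$, so $u_0=0$, a contradiction. Thus $u$ is constant on the coset.
\end{pf}

\subsection{The second order case}

Assume $q=n$ and, for a contradiction, $Z\nu\ne0$. Then
$$U=\{a\in H\,;\,X_a\nu=0\}$$
is an isotropic subspace. Let $\mathcal U$ be the span of the operators $X_hX_{h'}$; it contains $Z$. Let $\mathcal D=\{D\in\mathcal U\,;\,D\nu=0\}$. Through $(D,\mathsf p)\mapsto D\mathsf p$, the dual of $\mathcal U$ is the space of polynomials
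$$\mathsf p(z,t)=\tfrac12\Omega(Az,z)+ct,\qquad A\in\mathfrak{sp}(H),\ c\in\R.$$
We denote such a polynomial by $(A,c)$. Let $\mathcal P$ be the annihilator of $\mathcal D$. By the Lefschetz decomposition, we can represent $\xi$ by a covector such that $\Omega\wedge\xi=0$. We write $A\cdot\xi$ for its Lie derivative along the linear field $z\mapsto Az$.

\medskip
\textbf{Step 1.} \emph{Every $(A,c)\in\mathcal P$ satisfies}
\begin{equation}\label{eq:constraints}
A\cdot\xi=-\left(1+\tfrac n2\right)c\,\xi,\qquad Aa=\tfrac c2\,a\quad\text{for }a\in U.
\end{equation}

Let $Y(z)=Az+\frac c2z$. Then $X_h\mathsf p=\Omega(Y,h)$, that is, $d\mathsf p=\iota_Y\Omega+c\theta$. Consequently,
$$d(\mathsf p\,\xi-\theta\wedge\iota_Y\xi)=\iota_Y(\Omega\wedge\xi)+\theta\wedge(c\,\xi+d\iota_Y\xi)=\theta\wedge\left(A\cdot\xi+(1+\tfrac n2)c\,\xi\right).$$
This form is $\d(\mathsf p\,\xi)$. The components of the operator $u\mapsto\d(u\xi)$ belong to $\mathcal D$, so it vanishes. This is the first identity. If $a\in U$, then $X_hX_a\in\mathcal D$ for all $h$. So the linear function $X_a\mathsf p=\Omega(z,\frac c2a-Aa)$ is zero, which is the second identity.

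\medskip
\textbf{Step 2.} \emph{There is $(J,0)\in\mathcal P$ such that the symmetric form $b(z,h)=\Omega(Jz,h)$ is nonnegative, with kernel $U$.}

Consider the linear map $\mathcal U\to\mathrm{Sym}^2(H/U)$ which sends $X_hX_{h'}$ to the class of $h\cdot h'$. Its kernel is spanned by $Z$ and by the operators $X_hX_a$, $a\in U$, and the latter belong to $\mathcal D$. Suppose that the image of $\mathcal D$ contains the class of a sum of squares $\sum a_i^2$. Then $\sum X_{a_i}^2+cZ\in\mathcal D$ for some $c$. By Lemma \ref{lem:scalar}, all $a_i$ lie in $U$, and the class is zero.

So the image of $\mathcal D$ meets the positive semidefinite cone only at $0$. By separation, it is annihilated by a positive definite form $b$ on $H/U$. The polynomial $\mathsf p=\frac12b(z,z)$ satisfies $X_hX_{h'}\mathsf p=b(h,h')$, hence belongs to $\mathcal P$.

\medskip
\textbf{Step 3.} Let $\mathcal A$ be the affine space of all $A\in\mathfrak{sp}(H)$ which satisfy \eqref{eq:constraints} with $c=1$. It is nonempty, by Step 1 and because $Z\notin\mathcal D$. By Step 1 again, $e^{sJ}$ fixes $\xi$ and every vector of $U$. So conjugation by $e^{sJ}$ preserves $\mathcal A$.

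Let $U^\Omega$ be the symplectic orthogonal of $U$. Each $A\in\mathcal A$ preserves the flag $U\subset U^\Omega$. It acts by $\frac12$ on $U$, by $-\frac12$ on $H/U^\Omega$, and it induces an endomorphism $\bar A$ of $U^\Omega/U$. On this quotient, $e^{s\bar J}$ preserves the positive definite form $b$, so it stays in a compact group. Averaging over the closure of $\{e^{s\bar J}\}$, we find $A\in\mathcal A$ such that $\bar A$ commutes with $\bar J$. Then
$$b(\bar Az,z)=\Omega(\bar A\bar Jz,z)=-\Omega(\bar Jz,\bar Az)=-b(z,\bar Az),$$
so $\bar A$ is skew-symmetric for $b$.

All eigenvalues of $A$ therefore have real part $\ge-\frac12$. The eigenvalues of its action on $\Lambda^nH^*$ are sums of $n$ of them, and have real part $\ge-\frac n2$. But $\xi$ is an eigenvector with eigenvalue $-1-\frac n2$. This contradiction proves Theorem \ref{thm:liouville}.

\section{Rectifiability}

The goal of this section is a converse to Lemma \ref{lem:rectslices}.

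\begin{thm}\label{thm:slices}
Let $T$ be a compactly supported normal current of codimension $1\le q\le n$, with integer slices. Then $T=\sum_i\kappa_i\cur{\Sigma_i}\res A_i$, where the $A_i$ are disjoint Borel subsets of regular submanifolds $\Sigma_i$ and the $\kappa_i$ are integer valued functions. In particular, $T$ is integer rectifiable.
\end{thm}

Let $\mu=\|T\|$. For $p\in\HH$ and $r>0$, let $\phi_{p,r}(x)=\delta_{1/r}(p^{-1}x)$, and let $T_{p,r}$ be the image of $T$ under $\phi_{p,r}$. It has integer slices, and
$$\|T_{p,r}\|=r^{-m-1}(\phi_{p,r})_\#\mu,\qquad\|\partial_cT_{p,r}\|=r^{-w(m-1)}(\phi_{p,r})_\#\|\partial_cT\|.$$
Note that $w(m-1)\le m$. By the differentiation theorems, $\mu$-almost every $p$ is a Lebesgue point of $\vec T$, with $|\vec T(p)|=1$, and satisfies
\begin{equation}\label{eq:typical}
\limsup_{r\to0}\frac{\|\partial_cT\|(B(p,r))}{\mu(B(p,r))}<\infty,\qquad\liminf_{r\to0}\frac{\mu(B(p,r))}{r^Q}>0.
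\end{equation}
We call such points \emph{typical}. By (L1), we can fix a finite family $\mathcal V$ of oriented isotropic $q$-planes, stable under change of orientation, whose $q$-vectors span the dual of $E_0^q$.

\subsection{Densities}

Let $\Theta(p,r)=r^{-m-1}\mu(B(p,r))$.

\begin{lem}\label{lem:density}
We have $\mu\ll\mathcal H^{m+1}$ and, for $\mu$-almost every $p$,
$$0<\liminf_{r\to0}\Theta(p,r)\le\limsup_{r\to0}\Theta(p,r)<\infty.$$
\end{lem}

\begin{pf}
Each $\pi$ maps $\mathcal H^{m+1}$-null sets to null sets, and $\mu\le C\sum_{V\in\mathcal V}|T[v]|$. Hence $\mu\ll\mathcal H^{m+1}$. By Vitali's covering lemma, the set where the upper limit is infinite is $\mathcal H^{m+1}$-null, hence $\mu$-null.

Let $p$ be typical and assume that the lower limit is $0$. Start from a small radius $r$ at which $\Theta(p,r)$ is small, and halve it as long as $\mu(B(p,r/2))<2^{-Q-1}\mu(B(p,r))$. Each halving decreases $\Theta$, and the process stops by \eqref{eq:typical}. We obtain radii $r_j\to0$ such that
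$$\Theta_j=\Theta(p,r_j)\to0,\qquad\mu(B(p,r_j/2))\ge2^{-Q-1}\mu(B(p,r_j)).$$
Consider $T_j=\Theta_j^{-1}T_{p,r_j}$ on the open unit ball. The masses are at most $1$, the boundary masses tend to $0$ by \eqref{eq:typical}, and $\|T_j\|(B(1/2))\ge2^{-Q-1}$. A subsequence therefore converges boundedly to $\vec T(p)\nu$, for a nonzero measure $\nu$.

The atoms of the slices of $T_j$ have weights in $\Theta_j^{-1}\Z$, and $\Theta_j^{-1}\to\infty$. By Lemma \ref{lem:slices}, almost all slices of the limit vanish, along every $V$. By (L1), $\vec T(p)\nu=0$, a contradiction.
\end{pf}

\subsection{Blow-up}

Almost all of $\mu$ is carried by countably many Borel sets $E$, for each of which there are $V\in\mathcal V$, an integer $k\ge1$ and $c,r_0>0$ such that:
\begin{itemize}
\item[(E1)] $\vec T(v)>0$ on $E$;
\item[(E2)] almost every slice of $T\res E$ along $V$ is $0$ or $k$ times a Dirac mass;
\item[(E3)] $\mu(B(x,r))\ge cr^{m+1}$ for all $x\in E$ and $r\le r_0$.
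\end{itemize}
Indeed, the sets $G=\{\vec T(v)>0\}$, $V\in\mathcal V$, cover almost all of $\mu$, and $\mu$ is equivalent to $T[v]$ on $G$. For $O$ in a countable basis of open sets, let $Y$ be the set of $y$ such that $\lambda_y\res(O\cap G)$ is a single atom of weight $k$. Since the atoms of $\lambda_y$ are isolated, the sets $O\cap G\cap\pi^{-1}(Y)$ cover almost all of $G$. They satisfy (E1) and (E2), as do their Borel subsets. A further subdivision gives (E3), by Lemma \ref{lem:density}.

Fix such a set $E$. Let $p\in E$ be a typical point which is a $\mu$-density point of $E$ and satisfies the inequalities of Lemma \ref{lem:density}. Put $\xi=\vec T(p)$. Given $r_j\to0$, we can extract so that $\|T_{p,r_j}\|$ converges weakly to a measure $\nu$ with $\nu(B(r))\le Cr^{m+1}$. The boundary masses tend to $0$ locally, by \eqref{eq:typical}. Hence $T_{p,r_j}$ converges boundedly to $\xi\nu$, which is a cycle.

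The rescaled mass of $T\res(\HH\setminus E)$ tends to $0$ locally. So every point of $\spt\nu$ is a limit of points of $\phi_{p,r_j}(E)$. By (E3), every limit $x$ of such points satisfies
\begin{equation}\label{eq:lower}
\nu(B(x,r))\ge cr^{m+1}\quad\text{for all }r>0.
\end{equation}
After a further extraction, almost all slices of the rescaled $T\res(\HH\setminus E)$ tend to $0$ locally in mass. By (E2) and Lemma \ref{lem:slices},
\begin{equation}\label{eq:single}
\text{almost every slice of $\xi\nu$ along $V$ is $0$ or $k$ times a Dirac mass.}
\end{equation}

\begin{lem}\label{lem:graph}
$\spt\nu\cap V=\{0\}$.
\end{lem}

\begin{pf}
By Theorem \ref{thm:liouville}, $\nu=\nu_0\otimes dt$ for a measure $\nu_0$ on $H$. Let $S_0=\spt\nu_0$ and let $\pi_0:H\to V^\perp$ be the orthogonal projection. As $0\in\spt\nu$, it suffices to show that $\pi_0$ is injective on $S_0$.

We first show that its fibers are finite. By \eqref{eq:lower}, every Euclidean ball of radius $r$ centered on $S_0$ has $\nu_0$-measure at least $c'r^{m-1}$. By \eqref{eq:single}, $\xi(v)\,\pi_\#\nu\le k\,dy$, and $\xi(v)>0$. In view of \eqref{eq:pi}, $(\pi_0)_\#\nu_0$ has bounded density on $V^\perp$, whose dimension is $m-1$. Small balls of equal radius centered at distinct points of one fiber are disjoint and have the same projection. This bounds the number of such points.

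Let $z=z'+z''\in S_0$, with $z'\in V^\perp$ and $z''\in V$. Choose an open ball $B''\subset V$ centered at $z''$ such that $z'+\partial B''$ misses $S_0$. Then choose an open ball $B'\subset V^\perp$ centered at $z'$ such that $B'+\partial B''$ misses $S_0$. Put
$$O=(B'+B'')\times\R,\qquad Y=\pi(O)=B'\times\R.$$
The map $\pi:O\cap\spt\nu\to Y$ is proper. We claim that $\pi_\#(\nu\res O)$ is a constant multiple of $dy$ on $Y$.

Let $\psi\in C_c^\infty(Y)$ have integral zero. Write $\psi\,dy=d\beta$, with $\beta$ compactly supported in $Y$. Pick $\chi\in C_c^\infty(O)$ equal to $1$ near the compact set $O\cap\spt\nu\cap\pi^{-1}(\spt\beta)$. Near $\spt\nu$, the form $d(\chi\pi^*\beta)$ coincides with the Rumin form $\chi\pi^*(\psi\,dy)$. Since $\Pi$ is local and fixes Rumin $m$-forms,
$$0=(\xi\nu)\big(\d\Pi(\chi\pi^*\beta)\big)=(\xi\nu)\big(\Pi d(\chi\pi^*\beta)\big)=\pm\,\xi(v)\int_O\psi\circ\pi\,d\nu.$$
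This proves the claim. The constant is positive because $\nu(O)>0$. So, for almost every $y\in Y$, the slice of $\xi\nu$ has an atom in $O$.

If two distinct points of $S_0$ were in the same fiber, we could choose disjoint sets $O$ for them, with the same $B'$. Almost every slice over $Y$ would have two atoms, contradicting \eqref{eq:single}.
\end{pf}

\subsection{Proof of Theorem \ref{thm:slices}}

Let $E$ and $p$ be as above. We claim that, for some integer $i$,
\begin{equation}\label{eq:cone}
E\cap B(p,1/i)\cap p\,\mathcal C_{1/i}=\{p\}.
\end{equation}
Otherwise, there are points $x_i\in E\cap p\,\mathcal C_{1/i}$ with $0<r_i=d(p,x_i)\to0$. Blow up along a subsequence of $(r_i)$ such that $\phi_{p,r_i}(x_i)$ converges. The limit lies in $V$, has norm $1$, and belongs to $\spt\nu$ by \eqref{eq:lower}. This contradicts Lemma \ref{lem:graph}.

For each $i$, cut the set of points of $E$ which satisfy \eqref{eq:cone} into pieces of diameter $<1/i$. Proposition \ref{pro:vittone} applies to each piece. Since $\mu\ll\mathcal H^{m+1}$, the measure $\mu$ is carried by countably many disjoint Borel subsets of regular submanifolds.

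Let $A\subset\Sigma=\{f=0\}$ be one of them. Then $\mu\res A\ll\mu_f$, so $T\res A=\zeta\mu_f$ for a function $\zeta$ with values in $E_0^q$. The current $T\res A$ has integer slices. By \eqref{eq:muf}, for every isotropic $q$-plane,
$$\zeta(v)/\n_f(v)\in\Z\quad\mu_f\text{-almost everywhere on }\{\n_f(v)\ne0\}.$$
At almost every point, this holds simultaneously for a countable dense set of planes. At such a point, the continuous function $v\mapsto\zeta(v)/\n_f(v)$ is integer valued on its domain, which is open and nonempty. It is therefore equal to an integer $\kappa$ on some nonempty open set, and (L1) gives $\zeta=\kappa\,\n_f$. This is the required representation. By inner regularity, $T$ is a limit in mass of integer combinations of elementary currents.

\subsection{Proof of Theorem \ref{thm:closure}(1)}

If $1\le q\le n$, combine Lemma \ref{lem:rectslices}, Lemma \ref{lem:slices} and Theorem \ref{thm:slices}. If $q=0$, the currents are integer valued functions, which converge in $L^1$ by Lemma \ref{lem:flat}.

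The case $m\le n$ is known. By \cite[Theorem 1.1]{FP}, Rumin $m$-currents are the horizontal Federer--Fleming currents, with the same boundaries and comparable masses. By \cite[4.2.16]{Federer}, the limit is a horizontal Euclidean integral current. By \cite[Theorem 1.1]{FP} again, it is a metric integral current in $(\HH,d)$. It is thus a limit in mass of integer combinations of elementary currents \cite[Theorem 4.5]{AK}.

\section{Deformation}

From now on, $m$ is arbitrary, and $q=2n+1-m$.

\subsection{Intersection numbers}

Let $T$ be a compactly supported $m$-current and $\sigma$ an admissible $q$-chain. Define a distribution $I(T,\sigma)$ on $\HH$ by
$$\langle I(T,\sigma),\varphi\rangle=\int_\sigma T_\varphi,\qquad T_\varphi(x)=\int\varphi(g)\,T(gx)\,dg.$$
Here $T_\varphi$ is a smooth Rumin $q$-form. If $T$ is smooth, $I(T,\sigma)$ is the function $g\mapsto\int_{g\sigma}T$. In general, $I(T,\sigma)$ vanishes on the set of $g$ such that $g\sigma$ misses $\spt T$, and
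$$I(T,h\sigma)(g)=I(T,\sigma)(gh),\qquad I(\d T,\tau)=I(T,\partial\tau)$$
for $h\in\HH$ and admissible $(q+1)$-chains $\tau$. Fubini's theorem gives the first of the following bounds on the total variation, and the second one follows from it:
\begin{equation}\label{eq:I}
\|I(T,\sigma)\|_1\le C\M(T)\M(\sigma),\qquad\|I(T,\sigma)\|_1\le C\F(T)\N(\sigma).
\end{equation}
If $T\in L^1$, then $I(T,\sigma)\in L^1$. If $T$ is normal, \eqref{eq:homotopy} gives
\begin{equation}\label{eq:L1}
T=\alpha+\d\beta,\quad\text{with $\alpha,\beta\in L^1$ compactly supported},
\end{equation}
so $I(T,\sigma)\in L^1$ again.

\begin{lem}\label{lem:integer}
If $T$ is integer rectifiable and $\sigma$ is an admissible simplex, then $I(T,\sigma)$ is an integer valued $L^1$ function.
\end{lem}

\begin{pf}
By \eqref{eq:I}, this property is preserved by flat limits. So we may assume that $T$ is elementary.

Suppose first that $T$ comes from a Euclidean integer rectifiable current $\hat T$, which is always the case if $m\le n$ or $q=0$. Let $\Psi(p,x)=px^{-1}$. Then $\Psi_\#(\hat T\times\sigma)$ is integer rectifiable of top dimension, i.e. an integer valued $L^1$ function. Let $\tau(p)$ and $\tau'(x)$ be the unit tangent multivectors of $\hat T$ and $\sigma$, read in the left-invariant frame. Right translations preserve volume, so the Jacobian of $\Psi$ is $\pm\vol(\tau\wedge\tau')$, and
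$$\Psi_\#(\hat T\times\sigma)(\varphi\,\vol)=\pm\iint\varphi(px^{-1})\,\vol(\tau(p)\wedge\tau'(x))\,d\|\hat T\|(p)\,d\|\sigma\|(x).$$
One of $\tau,\tau'$ has degree $\le n$, hence is horizontal and isotropic, and its contraction with $\vol$ is a Rumin covector. So the right hand side equals $\pm\langle I(T,\sigma),\varphi\rangle$.

Now let $T=\cur\Sigma\res A$ and $1\le q\le n$. Given $\eta>0$, choose $\chi\in C_c^\infty(U)$, $0\le\chi\le1$, equal to $1$ near $A$, such that $\|\cur\Sigma\|(\spt\chi\setminus A)<\eta$. Let $\Sigma_j$ be the smooth approximations of Section \ref{sec:sub}. By Lemma \ref{lem:flat}, $\chi\cur{\Sigma_j}\to\chi\cur\Sigma$ in flat norm. The closure of $\{0<\chi<1\}$ is a compact subset of $\spt\chi\setminus A$, so its $\|\cur{\Sigma_j}\|$-measure is $<\eta$ for large $j$. Hence
$$\limsup_j\F\big(\cur{\Sigma_j}\res\{\chi=1\}-T\big)\le2\eta.$$
Thus $T$ is a flat limit of currents covered by the first case.
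\end{pf}

\subsection{An admissible fundamental cycle}

By \cite{WY}, for $k\le n$, every Lipschitz map from $\partial\Delta^k$ to $(\HH,d)$ has a Lipschitz extension to $\Delta^k$. For $k>n$, Euclidean Lipschitz extensions are available. So every compatible family of admissible faces bounds an admissible simplex. It follows that admissible simplices form a contractible simplicial set.

Let $\Gamma$ be the cocompact lattice $\Z^{2n}\times\frac12\Z$. It satisfies $\delta_2\Gamma\subset\Gamma$. Admissible integer chains form a free resolution of $\Z$ over $\Z\Gamma$, as do all singular chains. So they compute the homology of $\Gamma\backslash\HH$.

Choose a $\Gamma$-invariant admissible $(2n+1)$-cycle $\mathsf z$, finite modulo $\Gamma$, which represents the fundamental class of $\Gamma\backslash\HH$. The cycle $\delta_{1/2}\mathsf z$ is also $\Gamma$-invariant and represents the same class. Hence
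$$\delta_{1/2}\mathsf z-\mathsf z=\partial\mathsf b$$
for a $\Gamma$-invariant admissible integer chain $\mathsf b$, finite modulo $\Gamma$.

For a $q$-cochain $u$ and a simplex $\sigma$ of dimension $k$, let $\sigma\frown u=u(\sigma')\sigma''$, where $\sigma'$ is the front $q$-face and $\sigma''$ the back $(k-q)$-face. Recall that
\begin{equation}\label{eq:cap}
\partial\mathsf c\frown u=(-1)^q\partial(\mathsf c\frown u)+\mathsf c\frown(u\circ\partial).
\end{equation}
Write $\mathsf z=\sum_{\gamma\in\Gamma}\sum_\sigma n_\sigma\gamma\sigma$, where $\sigma$ runs over a finite set. Constant Rumin forms have closed left-invariant representatives. So, by de Rham's theorem on $\Gamma\backslash\HH$,
\begin{equation}\label{eq:cup}
\sum_\sigma n_\sigma\int_{\sigma'}\alpha\int_{\sigma''}\beta=\int_{\Gamma\backslash\HH}\alpha\wedge\beta\qquad(\alpha\in E_0^q,\ \beta\in E_0^m).
\end{equation}

\subsection{Proof of Theorem \ref{thm:def}}

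For $l\ge0$, let $\e_l=2^{-l}\e$, and let $\Gamma_l,\mathsf z_l,\mathsf b_l$ be the images of $\Gamma,\mathsf z,\mathsf b$ under $\delta_{\e_l}$. Then $\Gamma_0\subset\Gamma_l$ and $\mathsf z_{l+1}-\mathsf z_l=\partial\mathsf b_l$. Let $g$ be uniformly distributed in a bounded fundamental domain of $\HH/\Gamma_0$, and let $\E$ denote expectation.

For almost every $g$, the formula $u_T(\sigma)=I(T,\sigma)(g)$ defines a cochain on the countably many faces of the simplices of the $\mathsf z_l$ and $\mathsf b_l$, and $u_T\circ\partial=u_{\d T}$. Put
$$P_lT=g(\mathsf z_l\frown u_T),\qquad R_l=(-1)^qg(\mathsf b_l\frown u_T),\qquad S_l=g(\mathsf b_l\frown u_{\d T}).$$
These are finite admissible chains, supported within distance $C\e_l$ of $\spt T$. By \eqref{eq:cap},
\begin{equation}\label{eq:telescope}
P_{l+1}T-P_lT=\partial R_l+S_l,\qquad\partial P_lT=\pm P_l(\d T).
\end{equation}

\medskip
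\textbf{Estimates.} The covolume of $\Gamma_l$ is a constant times $\e_l^Q$. So, for every admissible $q$-simplex $\tau$,
$$\E\sum_{\gamma\in\Gamma_l}|u_T(\gamma\,\delta_{\e_l}\tau)|=C\e_l^{-Q}\,\|I(T,\delta_{\e_l}\tau)\|_1.$$
Dilation by $\delta_r$ multiplies the mass of a $k$-simplex by $r^{w(k)}$, and $Q-w(q)=w(m)$. Since only finitely many $\tau$ occur, \eqref{eq:I} gives
$$\E|P_lT|+\E|R_l|\le C\e_l^{-w(m)}\M(T),\qquad\E|S_l|\le C\e_l^{-w(m-1)}\M(\partial_cT),$$
and $\E|P_0T|\le C\e^{-Q}\F(T)$ if $\e\le1$. Multiplying by the masses of the back faces, we get
\begin{gather*}
\E\,\M(P_lT)\le C\M(T),\qquad\E\,\M(\partial P_lT)\le C\M(\partial_cT),\\
\E\,\M(R_l)\le C\e_l^{w(m+1)-w(m)}\M(T),\qquad\E\,\M(S_l)\le C\e_l^{w(m)-w(m-1)}\M(\partial_cT).
\end{gather*}
The last two exponents are at least $1$. So, almost surely, $\sum R_l$ and $\sum S_l$ converge in mass, and $P_lT$ converges weakly, by \eqref{eq:telescope}.

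\medskip
\textbf{The limit is $T$.} It suffices to show that $\E|P_lT(\omega)-T(\omega)|\to0$ for every test form $\omega$, and to apply this to a countable dense family. If $T$ is smooth,
$$P_lT(\omega)=\sum_{\gamma\in\Gamma_l}\sum_\sigma n_\sigma\int_{g\gamma\delta_{\e_l}\sigma'}T\int_{g\gamma\delta_{\e_l}\sigma''}\omega.$$
Replacing $T$ and $\omega$ by their values at $g\gamma$ changes each of the $O(\e_l^{-Q})$ relevant terms by $O(\e_l^{Q+1})$. By \eqref{eq:cup}, the resulting expression is a Riemann sum for $\int T\wedge\omega$. So $P_lT(\omega)\to T(\omega)$, uniformly in $g$.

In general, \eqref{eq:L1} and the density of smooth forms in $L^1$ allow us to write $T=T'+\alpha+\d\beta$, with compact supports, where $T'$ is smooth and $\alpha,\beta$ are arbitrarily small in $L^1$. The definition of $P_l$, its mass estimate and the second identity of \eqref{eq:telescope} apply to $L^1$ forms. Hence, uniformly in $l$,
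$$\E|P_l(\alpha+\d\beta)(\omega)|\le C\big(\|\alpha\|_1\|\omega\|_\infty+\|\beta\|_1\|\d\omega\|_\infty\big),$$
and $(\alpha+\d\beta)(\omega)$ obeys the same bound. The claim follows.

\medskip
\textbf{Conclusion.} Almost surely, $T=P+\partial_cR+S$, where $P=P_0T$, $R=\sum R_l$ and $S=\sum S_l$. By Markov's inequality, we can choose $g$ so that each of the six quantities estimated in Theorem \ref{thm:def} is at most seven times its expectation. If $T$ is integer rectifiable, Lemma \ref{lem:integer} shows that $u_T$, and hence $u_T\circ\partial$, is almost surely integer valued. Then $P$, $R_l$ and $S_l$ are integer admissible chains, and $R$ and $S$ are integer rectifiable.

\section{Compactness}

\subsection{Proof of Theorem \ref{thm:closure}(2)}

Let $T$ be integer rectifiable and normal. Apply Theorem \ref{thm:def} with $\e\to0$. The integer admissible chains $P$ converge weakly to $T$. Their boundaries are integer rectifiable cycles with bounded masses and supports, and they converge weakly to $\partial_cT$. Theorem \ref{thm:closure}(1) shows that $\partial_cT$ is integer rectifiable.

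\subsection{Proof of Theorem \ref{thm:compact}}

Let $T_j$ be integral currents supported in $K$, with $\N(T_j)\le\Lambda$. After extraction, they converge weakly to a current $T$ supported in $K$, with $\N(T)\le\Lambda$. By Theorem \ref{thm:closure}, $T$ is integral. By Lemma \ref{lem:flat}, $\F(T_j-T)\to0$.

Fix $\e\le1$ so small that $K'$ contains the closed $C\e$-neighborhood of $K$. Apply Theorem \ref{thm:def} to $T_j-T$. For large $j$, the integer chain $P$ satisfies $|P|\le C\e^{-Q}\F(T_j-T)<1$, so it is zero. Then $T_j-T=\partial_cR+S$, where $R$ and $S$ are integer rectifiable and supported in $K'$. Thus $\mathcal F_{K'}(T_j-T)\le2C\e\Lambda$ for large $j$. Since $\e$ is arbitrarily small, the theorem follows.

\subsection{Applications}

The exponents below are those found by Young for Lipschitz chains at large scales \cite{Young13,Young16}.

\begin{cor}\label{cor:iso}
Let $T$ be an integral Rumin cycle of dimension $1\le m\le2n$. Then $T=\partial_cR$ for an integral current $R$ such that
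$$\M(R)\le C\,\M(T)^{w(m+1)/w(m)}.$$
If $T$ bounds an integral current supported in a compact set $K$, then among these currents there is one of least mass.
\end{cor}

\begin{pf}
We may assume $T\ne0$. In Theorem \ref{thm:def}, take $\e^{w(m)}=2C\M(T)$. Then $|P|<1$, so $P=0$. Also $S=0$, and the first assertion follows. The second follows from Theorem \ref{thm:compact} and the lower semicontinuity of mass.
\end{pf}

\section{A counterexample}

We prove Theorem \ref{thm:example}. Graphs of H\"older functions of the central variable in $\HH^1\times\R$ were used in \cite{JNV} to disprove an intrinsic Rademacher theorem. We use a monotone function, in order to keep the mass finite.

Let $(x,y,t,s)$ be coordinates on $\mathbb G=\HH^1\times\R$, with $s$ of weight $1$. Rumin $2$-forms on $\mathbb G$ are the combinations of
$$dx\wedge ds,\quad dy\wedge ds,\quad dx\wedge\theta,\quad dy\wedge\theta.$$
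Rumin's embedding $\Pi_E$ of his complex into de Rham's complex satisfies $\Pi_E\d=d\,\Pi_E$, and modifies such a form by a multiple of $\theta\wedge ds$, see \cite{Rumin05}. Therefore, a Euclidean rectifiable $2$-cycle on whose tangent planes $\theta\wedge ds$ vanishes defines a Rumin cycle by integration.

Let $\gamma$ be a closed horizontal polygon in $\HH^1$, obtained by lifting a planar figure eight of signed area zero. We may assume that it contains a segment $I$ of the $y$-axis whose planar projection is covered only once. Let $c$ be a closed Lipschitz curve in the center $\{(0,0,t,s)\}$ of $\mathbb G$. Let $T_c$ be the image of $\gamma\times c$ under multiplication. Its tangent $2$-vectors have the form $X_h\wedge(\dot tZ+\dot s\,\partial_s)$. They annihilate $\theta\wedge ds$ and $dx\wedge dy$. So $T_c$ is a Rumin cycle whose mass measure is its Riemannian mass measure. In particular, $\M(T_c)\le\mathrm{length}(\gamma)\,\mathrm{length}(c)$.

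Let $\beta=(\alpha-1)/2\in(\frac12,1)$. Let $\mathsf C\subset[0,1]$ be the symmetric self-similar Cantor set of dimension $\beta$ with two pieces, and let $F:[0,1]\to[0,1]$ be its Cantor function. Let $c$ be the graph $s=F(t)$, closed up by two segments through $(t,s)=(1,0)$. It is a uniform limit of closed polygons $c_j$ of length $4$ whose edges are parallel to the axes. The cycles $T_{c_j}$ are polyhedral, and their faces lie in cosets of the homogeneous subgroups generated by $X_h$ and $Z$, or by $X_h$ and $\partial_s$. Their masses and supports are bounded. They converge to $T=T_c$ weakly, hence in the flat topology, by \cite[Theorem 1]{JP}.

Consider the compact set
$$\mathsf X=\{(0,y,t,F(t))\,;\,y\in I,\ t\in\mathsf C\}.$$
Since $\mathsf C$ is Lebesgue null, the length measure of the graph of $F$ over $\mathsf C$ is $dF$. So $\|T\|\res\mathsf X=dy\otimes dF$. On the abelian subgroup $\{x=0\}$, the homogeneous distance is comparable to $|y-y'|+|t-t'|^{1/2}+|s-s'|$. As $F$ is H\"older of exponent $\beta>\frac12$, on $\mathsf X$ it is comparable to $|y-y'|+|t-t'|^{1/2}$. The measure $dF$ is Ahlfors regular of dimension $\beta$ for $|t-t'|$. Therefore $\|T\|\res\mathsf X$ is Ahlfors regular of dimension $1+2\beta=\alpha$. This completes the proof.

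\end{document}
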